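\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm0}{Theorem}
\newtheorem*{thm1}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{step}{Step}
\newtheorem{case}{Case}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bc}{\mathbb{C}}
\newcommand{\bp}{\mathbb{P}}
\newcommand{\bq}{\mathbb{Q}}
\newcommand{\br}{\mathbb{R}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\mult}{mult}
\numberwithin{equation}{section}

\title{Irrational pencils on Milnor fibers of line arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}

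\begin{document}

\begin{abstract}
Let $F$ be the Milnor fiber of an arrangement of non-concurrent lines in the complex projective plane. We prove that $F$ dominates a curve of genus at least two only for the Hesse arrangement.

In particular, no monodromy eigenvalue of order five on $H^1(F)$ comes from an orbifold pencil. Five is the only order left open in the vanishing conjecture of Papadima and Suciu, and that conjecture is thereby reduced to a single case of Albanese dimension two. The proof rests on a sharp inequality for the roots of three binary forms with zero sum, which implies that every multinet has a transversal base point.
\end{abstract}

\maketitle

\section*{Introduction}

By the work of Arapura~\cite{ara} and of Artal, Cogolludo and Matei~\cite[Theorem~1]{acm}, a component of a characteristic variety $\Sigma_k(X)$ of a quasi-projective manifold is either pulled back from an orbifold curve or an isolated torsion point. To use this for a given class of manifolds one has to know which curves they map onto. We study this question for Milnor fibers of line arrangements, where it is tied to the long-standing problem of computing the monodromy on the first cohomology.

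Let $\cA$ be a set of $d$ lines in $\bp^2$, not all through one point, with reduced equation~$f$. Its complement is denoted by $U$, and its Milnor fiber $\{f=1\}\subset\bc^3$ by~$F$. The \emph{Hesse arrangement} consists of the four triangles in the pencil spanned by $xyz$ and $x^3+y^3+z^3$. The genus of an open curve is that of its smooth completion. This is our main result.

\begin{thm0}\label{thm-main}
The Milnor fiber $F$ admits a non-constant morphism to a curve of genus at least two if and only if $\cA$ is projectively equivalent to the Hesse arrangement.
\end{thm0}

Curves of genus one occur for every $3$-net, see Dimca and Papadima~\cite{dp}. The question in higher genus is related to a conjecture of Papadima and Suciu~\cite[Conjecture~1.9]{ps}, whose vanishing part says that the monodromy on $H^1(F;\bc)$ has no eigenvalue of prime power order greater than four. The best result in this direction is the following one, which we use.

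\begin{thm1}[Xie, Yu and Zheng {\cite[Theorem~1.6]{xyz}}]
Every eigenvalue of the monodromy on $H^1(F;\bc)$ has order at most five.
\end{thm1}

They also exclude order five for real arrangements. We exclude it, for all complex arrangements, whenever it would come from a pencil. Let $\xi_\lambda$ be the character of $\pi_1(U)$ that sends every meridian to~$\lambda$.

\begin{thm0}\label{thm-five}
Let $\lambda$ have order five. Then $\xi_\lambda$ is not the pull-back of a point of $\Sigma_1(C_\varphi)$ by an orbifold morphism $U\to C_\varphi$. If $\lambda$ is an eigenvalue on $H^1(F;\bc)$, then it is simple, $\xi_\lambda$ is isolated in $\Sigma_1(U)$, and $F$ dominates the Jacobian of $y^2=x^5+1$.
\end{thm0}

We have not been able to rule out this last possibility, so the vanishing conjecture itself remains open.

Both theorems depend on a statement about multinets. By Falk and Yuzvinsky~\cite{fy}, these correspond to pencils of plane curves with at least three \emph{completely reducible} members, that is, products of linear forms, possibly repeated.

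\begin{thm0}\label{thm-multinet}
Consider a pencil of plane curves without fixed components. Assume that it has $\kappa\geq3$ completely reducible members, whose lines are not all concurrent.
\begin{enumerate}
\item\label{mn1} There is a base point at which the members are smooth and pairwise transversal.
\item\label{mn2} If $\kappa\geq4$, the pencil is the Hesse pencil.
\end{enumerate}
\end{thm0}

The difficult part is~\eqref{mn1}. It comes from an inequality for binary forms (Theorem~\ref{thm-binary}), which holds in every degree except one. Part~\eqref{mn2} is the problem posed at the end of~\cite{yuz} and recorded as a conjecture in~\cite{farkas}. Pereira and Yuzvinsky~\cite{py} showed that $\kappa\leq5$, and~\cite{yuz}, following Stipins, gives $\kappa\leq4$ and transversality for $\kappa=4$. Our proof does not use these bounds.

Two of our tools are borrowed. Balanced Hermitian metrics and the related matrix scaling are used in incidence geometry in~\cite{dsw}, and de~Borbon and Panov~\cite{dbp} use the former to prove inequalities of Hirzebruch type. The idea of bounding a pencil through the flexes of its members comes from~\cite{py}.

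Notation and balanced metrics are introduced in~\S\ref{sec-prelim}. The inequality for binary forms is proved in~\S\ref{sec-binary}, and Theorem~\ref{thm-multinet} in~\S\ref{sec-multinet}. In~\S\ref{sec-flex} we classify the fibrations that are invariant under the monodromy. The main work there is to exclude non-linear components of the special members. Invariance is shown to be automatic in~\S\ref{sec-forms}, where Theorems~\ref{thm-main} and~\ref{thm-five} are deduced. The examples of~\S\ref{sec-exam} show that the hypotheses are needed.

\section{Preliminaries}\label{sec-prelim}

We write $m_p$ for the number of lines of $\cA$ through a point $p$, and $m_p(\cB)$ for the same number in a subarrangement~$\cB$. The monodromy $T$ of $F$ is multiplication by $e^{2\pi i/d}$, and $F/\langle T\rangle=U$. The eigenspaces of $T$ on $H^1(F;\bc)$ are the spaces $H^1(U;\bc_{\xi_\lambda})$ with $\lambda^d=1$.

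Let $\tilde\bp$ be the blow-up of $\bp^2$ at all intersection points of $\cA$, with exceptional curves~$E_p$. The normalization $\bar Y$ of $\tilde\bp$ in $\bc(F)$ has cyclic quotient singularities. Let $Y$ be its minimal resolution. The exceptional curves of $Y\to\bar Y$ are rational, and so are the curves over the strict transforms of the lines. Restriction identifies $H^1(Y;\bc)$ with the sum of the eigenspaces of $H^1(F;\bc)$ for $\lambda\neq1$, see~\cite[Lemma~3.1]{xyz}.

For a non-zero vector $v$ of a Hermitian space, $P_v$ is the orthogonal projector onto~$\bc v$.

\begin{dfn}
Positive weights $w_i$, with sum $w$, on non-zero vectors $v_i\in\bc^r$ are \emph{stable} if the vectors in any subspace $V'\neq0,\bc^r$ have total weight less than $w\dim V'/r$.
\end{dfn}

The next lemma is a standard case of the Kempf--Ness theorem~\cite{kn}, see also~\cite{barthe} and~\cite[\S2]{dbp}.

\begin{lem}\label{lem-balanced}
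For stable weights there is a Hermitian metric, unique up to scale, such that $\sum w_iP_{v_i}=\frac wrI$. It is called the \emph{balanced} metric.
\end{lem}

We apply this to linear forms on $\bc^3$, and write $P_L$ for the projector onto the equation of a line~$L$. The two-dimensional subspaces are the spaces $W_p$ of forms vanishing at a point~$p$. Put $w_p=\sum_{L\ni p}w_L$. Stability means that $w_L<w/3$ for all $L$ and $w_p<2w/3$ for all~$p$. The following is a weighted form of an inequality of Langer~\cite{langer}, with the proof of~\cite{dbp}.

\begin{lem}\label{lem-langer}
For stable weights and any finite set $X\subset\bp^2$,
\[
\sum_{p\in X}\Big(w_p^2-2\sum_{L\ni p}w_L^2\Big)\leq\tfrac23w^2 .
\]
\end{lem}

\begin{proof}
In the balanced metric, $\sum_{L,L'}w_Lw_{L'}\tr(P_LP_{L'})=w^2/3$, and all terms are non-negative. The operator $\sum_{L\ni p}w_LP_L$ has rank at most two, so its square has trace at least $w_p^2/2$. Hence the pairs of distinct lines through $p$ contribute at least $w_p^2/2-\sum_{L\ni p}w_L^2$.
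\end{proof}

\begin{lem}\label{lem-two}
Let $\cA=\cB\sqcup\cC$ with $|\cB|\geq2$ and $\cC\neq\emptyset$. Call a point \emph{mixed} if it lies on lines of both parts. Assume that every mixed point lies on at least three lines of $\cC$ and misses some line of~$\cB$. Let $X$ be a finite set containing the mixed points, and put
\[
s(\cB)=|\cB|^{-2}\sum_{p\in X}m_p(\cB)\big(m_p(\cB)-2\big),
\]
and likewise for $\cC$. Then $s(\cB)+s(\cC)\leq\frac23$ and $s(\cB)+4s(\cC)\leq2$.
\end{lem}

\begin{proof}
A point $p$ on a line of $\cC$ misses some $L\in\cB$. The lines of $\cC$ through $p$ meet $L$ at distinct mixed points, so $3m_p(\cC)\leq|\cC|$.

For $\beta\in\{\frac32,1\}$, spread the weight $\beta$ evenly over $\cB$ and the weight $3-\beta$ evenly over~$\cC$. Each line has weight less than~$1$. A point on a line of $\cC$ has weight less than $\beta+(3-\beta)/3\leq2$, and any other point has weight at most~$\beta$. So the weights are stable. Since $\sum_{p\in X}m_p(\cB)m_p(\cC)=|\cB||\cC|$, Lemma~\ref{lem-langer} gives
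\[
\beta^2s(\cB)+(3-\beta)^2s(\cC)+2\beta(3-\beta)\leq6. \qedhere
\]
\end{proof}

\section{Binary forms with zero sum}\label{sec-binary}

Let $W$ be a Hermitian space of dimension two. For a non-zero form $H=\ell_1\cdots\ell_n$, with $\ell_j\in W$, put
\[
A(H)=\frac1n\sum_jP_{\ell_j},\qquad M(H)=\prod_j\|\ell_j\|^{2/n}.
\]
Using the Pauli matrices $\sigma$, write $A(H)=\frac12(I+b\cdot\sigma)$. Then $b\in\br^3$ is the barycenter of the points $[\ell_j]$ on the unit sphere $\bp(W)$. We have $\tr(AA')=\frac12(1+\langle b,b'\rangle)$. An operator $tI+v\cdot\sigma$ is positive semidefinite exactly when $|v|\leq t$.

\begin{thm}\label{thm-binary}
Let $H_1+H_2+H_3=0$, where the $H_i$ are pairwise coprime forms of degree $n\geq2$, and let $A_i=A(H_i)$. Then
\[
\tr(A_1A_2)+\tr(A_1A_3)+\tr(A_2A_3)\geq1 .
\]
If equality holds, two of the $H_i$ are powers of orthogonal linear forms.
\end{thm}

With $\beta_{ij}=\langle b_i,b_j\rangle$, the inequality reads
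\begin{equation}\label{eq-beta}
1+\beta_{12}+\beta_{13}+\beta_{23}\geq0 .
\end{equation}
We will locate the roots of a sum of two forms by writing it as a determinant. An $n\times n$ matrix $\cN$ with entries in $W$ is a linear map $\bc^n\to\bc^n\otimes W$. Let $\|\cN\|$ be its operator norm. Let $\Gamma(\cN)=\frac1n\sum_{i,j}\cN_{ij}\cN_{ij}^*$, an operator on $W$; it is $\frac1n$ times the partial trace of $\cN\cN^*$.

\begin{lem}\label{lem-schur}
Let $\det\cN=H\neq0$ and $\|\cN\|^2\leq R$. Put $A=A(H)$ and $M=M(H)$. Then $M\leq R$ and
\begin{align}
\Gamma(\cN)&\geq RA-(R-M)I,\label{eq-schur1}\\
\Gamma(\cN)&\geq MA-M\log(R/M)\,(I-A).\label{eq-schur2}
\end{align}
\end{lem}

\begin{proof}
Two square matrices can be made upper triangular simultaneously by unitary factors on the left and on the right (generalized Schur decomposition). Such factors change none of the data. As $\dim W=2$, we may assume that $\cN$ is triangular. Its diagonal entries $\ell_j$ are then the factors of~$H$. The numbers $w_j=\|\ell_j\|^2$ are at most $R$, their geometric mean is $M$, and $\Gamma(\cN)\geq\frac1n\sum w_jP_{\ell_j}$. For a projector $P$ and $0<w\leq R$ we have
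\begin{align*}
wP&\geq RP-(R-w)I,\\
wP&\geq MP+M\log(w/M)I-M\log(R/M)(I-P),
\end{align*}
as one checks on the image and on the kernel of~$P$. Average over $j$, using $\frac1n\sum w_j\geq M$ and $\sum\log(w_j/M)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{thm-binary}} for $n=2$]
The three pairs of roots are orbits of a M\"obius involution. After a rotation its fixed points are $(w,0,\pm v)$, with $0\leq w<1$ and $v=\sqrt{1-w^2}$. The M\"obius transformation
\[
(x,y,z)\mapsto(x+w,vy,vz)/(1+wx)
\]
of the unit sphere sends the poles to these points. So the orbits are the images of the pairs $\{(x,y,z),(-x,-y,z)\}$, and their barycenters are
\[
b=\frac{\big(w(1-x^2),\,-vwxy,\,vz\big)}{1-w^2x^2}.
\]
Let $u\in\br^2$ consist of the last two coordinates of~$b$. Since
\[
2|vwxy|+2|vz|\leq(v^2+w^2y^2)+(v^2x^2+z^2)\leq2(1-w^2x^2),
\]
$u$ lies in the square with vertices $(\pm1,0)$, $(0,\pm1)$. The function $1+\sum_{i<j}\langle u_i,u_j\rangle$ is affine in each $u_i$. At vertices it equals $\frac12(|u_1+u_2+u_3|^2-1)\geq0$, so it is non-negative on the square.

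If $w>0$, the first coordinate of $b$ is non-negative and vanishes for one orbit only, so~\eqref{eq-beta} holds strictly. If $w=0$, the left side of~\eqref{eq-beta} is $\frac12\prod(1+z_i)+\frac12\prod(1-z_i)$. This vanishes only if both poles are among the three orbits.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{thm-binary}} for $n\geq3$]
Put $M_i=M(H_i)$. Order and scale the forms so that $M_3\geq M_1\geq M_2$ and $M_1+M_2=1$. Set
\begin{gather*}
m=M_2,\qquad\tau=M_1M_2\leq\tfrac14,\qquad g=\tr(A_1A_2),\qquad s=\tfrac12|b_1+b_2|,\\
\delta_i=1-|b_i|^2,\qquad\delta=\delta_1+\delta_2,\qquad\Delta=1-M_3\leq m.
\end{gather*}
Assume that
\begin{equation}\label{eq-neg}
1+\beta_{12}+\beta_{13}+\beta_{23}\leq0 .
\end{equation}
It suffices to prove $s=\delta=0$. Indeed, this says that $H_1$ and $H_2$ are powers of orthogonal forms, and then~\eqref{eq-neg} is an equality. Note that~\eqref{eq-neg} gives $2g=1+\beta_{12}\leq-\langle b_3,b_1+b_2\rangle\leq2s$.

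\begin{step}
With $\theta=1-\frac32\tau$, we have $\Delta\geq0$ and
\begin{equation}\label{eq-I}
m\delta\leq4s(\Delta-\theta s).
\end{equation}
\end{step}

Write $H_1=\prod\ell_j$ and $H_2=(-1)^{n-1}\prod\ell'_j$, with $\|\ell_j\|^2=M_1$ and $\|\ell'_j\|^2=M_2$. Define
\[
\cM e_j=e_j\otimes\ell_j+e_{j+1}\otimes\ell'_j\qquad(j\bmod n).
\]
Then $\det\cM=-H_3$ and $\Gamma(\cM)=M_1A_1+M_2A_2$. Moreover $\cM^*\cM=I+E$, where the entries of $E$ are $E_{j+1,j}=\ell_{j+1}^*\ell'_j$, their conjugates $E_{j,j+1}$, and zeros. Thus $\tr E=0$ and $\|E\|\leq2\sqrt\tau\leq1$.

Let $\cN=\cM e^{-E/2}$, which has the same determinant. On $[-1,1]$ we have $(1+t)e^{-t}\leq1-t^2/4$: the difference has derivative $t(e^{-t}-\frac12)$, vanishes at $0$, and is positive at~$1$. Hence $\|\cN\|\leq1$, and $\Delta\geq0$ by Lemma~\ref{lem-schur}.

Write $e^{-E}=I-E+E'$, where $E'\geq0$. Since $n\geq3$, two consecutive columns of $\cM$ share exactly one row. Taking the partial trace of $\cM e^{-E}\cM^*$ we get
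\[
\Gamma(\cN)=M_1A_1+M_2A_2-\frac\tau n\sum_j\big(P_{\ell_{j+1}}P_{\ell'_j}+P_{\ell'_j}P_{\ell_{j+1}}\big)+\Gamma',
\]
where $\Gamma'\geq0$ and
\[
\tr\Gamma'=\frac1n\tr\big((I+E)E'\big)\leq\frac3{4n}\tr E^2=\frac{3\tau}{2n}\sum_j\tr\big(P_{\ell_{j+1}}P_{\ell'_j}\big).
\]
Apply~\eqref{eq-schur1} with $R=1$, bound $\Gamma'$ by $(\tr\Gamma')I$, and average over all orderings of the~$\ell'_j$. This gives
\[
A_3\leq M_1A_1+M_2A_2-\tau(A_1A_2+A_2A_1)+\big(\Delta+\tfrac32\tau g\big)I .
\]
As $A_1A_2+A_2A_1=gI+\frac12(b_1+b_2)\cdot\sigma$, it follows that
\[
|b_3-M_1b_1-M_2b_2+\tau(b_1+b_2)|\leq2\Delta+\tau g\leq2\Delta+\tau s .
\]
Take the scalar product with $b_1+b_2$ and use the identity
\[
1+\beta_{12}+\langle M_1b_1+M_2b_2,\,b_1+b_2\rangle=4s^2+M_2\delta_1+M_1\delta_2 .
\]
Then~\eqref{eq-neg} yields $0\geq4s^2+m\delta-4\tau s^2-2s(2\Delta+\tau s)$, which is~\eqref{eq-I}.

\begin{step}
With $c=2-2m+2\sqrt\tau$, we have
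\begin{equation}\label{eq-II}
4\Delta(1-s^2)\leq c\,\delta,\qquad\text{strictly if }\delta>0 .
\end{equation}
\end{step}

Form the matrix $\cM$ from $H_2$ and $H_3$ instead. Its determinant is $-H_1$ and its norm is at most $\sqrt{M_2}+1$. Apply~\eqref{eq-schur2} with $R=(1+\sqrt{M_2})^2$. If $\sqrt{M_2}=\tanh u$, then
\[
M_1\log(R/M_1)=2M_1u\leq2M_1\sinh u=2\sqrt\tau=:\eta .
\]
Therefore $M_1A_1-\eta(I-A_1)\leq M_2A_2+M_3A_3$, that is,
\[
|(M_1+\eta)b_1-M_2b_2-M_3b_3|\leq M_2+M_3-M_1+\eta .
\]
Take the scalar product with $b_1$, and use $|b_1|\leq1-\delta_1/2$, which is strict if $\delta_1>0$. We obtain
\[
-M_2\beta_{12}-M_3\beta_{13}\leq M_2+M_3-2M_1+\tfrac12\delta_1(3M_1-M_2-M_3+\eta).
\]
The same holds with the indices $1$ and $2$ exchanged. In both cases the last bracket is at most $2-4m+\Delta+\eta$. By~\eqref{eq-neg}, the sum of the two left sides is at least $M_3-\Delta\beta_{12}$. Hence
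\[
\Delta(1-\beta_{12})\leq\tfrac12\delta(2-4m+\Delta+\eta).
\]
Now~\eqref{eq-II} follows from $1-\beta_{12}=2-2s^2-\delta/2$ and $\Delta\leq m$.

\begin{step}
Conclusion.
\end{step}

If $s=0$, then $\delta=0$ by~\eqref{eq-I} and we are done. Suppose that $s>0$. By~\eqref{eq-I}, $0<\frac58s\leq\Delta\leq\frac12$. So $s<1$, and~\eqref{eq-II} forces $\delta>0$. Combining the two inequalities,
\[
\Delta^2-m^2s^2\leq\Delta^2(1-s^2)\leq m\Delta(1-s^2)<c\,s(\Delta-\theta s).
\]
Thus the quadratic form $\Delta^2-c\,s\Delta+(c\,\theta-m^2)s^2$ takes a negative value, and $c^2+4m^2>4c\,\theta$. But $c\geq2$ and $\tau\leq\frac14$, so
\[
c+\frac{4m^2}c\leq c+2m^2=2-2\tau+2\sqrt\tau\leq4-6\tau=4\theta .
\]
This is a contradiction.
\end{proof}

\section{Base points of multinets}\label{sec-multinet}

Let $H_1,\dots,H_\kappa$ be the completely reducible members in Theorem~\ref{thm-multinet}, and let $n$ be their degree. The lines of $H_c$ form the \emph{class} $c$, and $\mu_L$ is the multiplicity of a line~$L$. We first recall some facts from~\cite{fy}.

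At a base point $p$, the initial form $H_{c,p}$ of $H_c$ is, up to a constant, the product of its factors that vanish at~$p$. These forms are pairwise coprime, and any three of the $H_c$ are linearly dependent. Hence the $H_{c,p}$ have a common degree $n_p$ and satisfy the same linear relations as the~$H_c$. By B\'ezout's theorem $\sum_pn_p^2=n^2$, and $\sum_{p\in L}n_p=n$ for every line $L$ of a class.

Given $p$, choose such a line $L$ that misses~$p$. The lines through $p$ in two other classes meet $L$ at distinct base points, so $n\geq2n_p$. In particular $\mu_L\leq n/2$ for all lines. It follows that the weights $\mu_L$ on any three or four classes are stable.

Given a Hermitian metric, put $T_c=\frac1n\sum\mu_LP_L$, the sum being over the class~$c$, and put $A_{c,p}=A(H_{c,p})$ in~$W_p$. Then $\tr T_c=1$, so $\tr T_c^2\geq\frac13$, with equality only if $T_c=\frac13I$. Lines of different classes meet at base points, hence
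\begin{equation}\label{eq-bezout}
\tr(T_cT_{c'})=\sum_p\frac{n_p^2}{n^2}\tr(A_{c,p}A_{c',p})\qquad(c\neq c').
\end{equation}

\begin{proof}[Proof of Theorem~{\rm\ref{thm-multinet}\eqref{mn1}}]
Use the balanced metric of the first three classes, so that $T_1+T_2+T_3=I$. Then
\[
\sum_{c<c'}\tr(T_cT_{c'})=\frac12\Big(3-\sum_c\tr T_c^2\Big)\leq1 .
\]
Suppose that $n_p\geq2$ for all~$p$. Theorem~\ref{thm-binary} and~\eqref{eq-bezout} give the opposite inequality. So $T_c=\frac13I$, and equality holds in Theorem~\ref{thm-binary} at every~$p$. Thus two classes have a single line through $p$, of multiplicity $n_p\geq2$, and these two lines are orthogonal. The third class has $n_p$ lines of multiplicity one through~$p$.

Say that class $3$ contains a line of multiplicity one. It meets every line of the classes $1$ and $2$ at a base point, so these classes contain no such line. The orthogonal pair therefore always lies in the classes $1$ and~$2$. This gives $\tr(T_1T_2)=0$, a contradiction.
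\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{thm-multinet}\eqref{mn2}}]
Use the balanced metric of four classes. Then
\begin{align*}
\sum_{c\neq c'}\tr(T_cT_{c'})&=\tfrac{16}3-\sum_c\tr T_c^2\leq4,\\
\sum_{c\neq c'}\tr(A_{c,p}A_{c',p})&=\tr\Big(\sum_cA_{c,p}\Big)^2-\sum_c\tr A_{c,p}^2\geq8-4 .
\end{align*}
By~\eqref{eq-bezout} equality holds throughout. So $T_c=\frac13I$, and the $A_{c,p}$ are projectors of rank one with sum $2I$ on~$W_p$. The pencil of initial forms at $p$ then has four totally ramified members, which forces $n_p=1$.

The four lines through $p$ have the cross-ratio of the four members, as in~\cite{knp}, and the metric of $W_p$ is balanced for them. By the uniqueness in Lemma~\ref{lem-balanced}, $\tr(A_{c,p}A_{c',p})$ does not depend on~$p$. By~\eqref{eq-bezout} it equals~$\frac13$. So the four lines form a regular tetrahedron on the sphere $\bp(W_p)$.

Represent the lines by unit vectors, and let $\zeta=e^{2\pi i/3}$. For $v$ in class $1$, the reflection $R_v=I+(\zeta-1)P_v$ rotates each tetrahedron with vertex~$v$. Hence it permutes the lines of the other three classes. Let $w$ be one of these, and let $v'\neq v$ be in class~$1$. Then
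\[
\langle R_v^jw,v'\rangle=\zeta^j\alpha+\beta,\qquad\alpha=\langle w,v\rangle\langle v,v'\rangle,
\]
has modulus $1/\sqrt3$ for $j=0,1,2$, so $\alpha\beta=0$. Since $|\alpha|<1/\sqrt3$, we get $\alpha=0$. Thus class $1$ is orthonormal, and it is a basis because $T_1=\frac13I$.

Take this basis as coordinates, with phases such that $w$ is proportional to $x+y+z$. The reflections produce the nine lines $x+\zeta^iy+\zeta^jz$. We obtain the Hesse arrangement, and the pencil is the pencil of cubics through its nine quadruple points.
\end{proof}

\section{Invariant fibrations and flexes}\label{sec-flex}

A \emph{fibration} is a surjective morphism $Y\to B$ with connected fibers onto a smooth curve. It is \emph{invariant} if $T$ permutes its fibers. This section proves the following result.

\begin{thm}\label{thm-inv}
If $Y$ has an invariant fibration over a curve $B$ of genus at least two, then $\cA$ is the Hesse arrangement. The curve is $z^4=\prod_{c=1}^4(t-t_c)$, and $T$ generates its group of deck transformations over the $t$-line.
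\end{thm}

Fix such a fibration, and let $N$ be the order of $T$ on~$B$. Since $B$ is not rational, the fibration factors through $\bar Y$. It descends to a morphism $t:\tilde\bp\to B/\langle T\rangle=\bp^1$ with irreducible general fiber. Let $X$ be the set of points $p$ such that $t$ is not constant on $E_p$, and let $S$ be the blow-up of $\bp^2$ at~$X$. Then $t$ is a morphism on~$S$. It is given by a pencil of some degree $n$, all of whose members have the same multiplicity $n_p$ at $p\in X$. Plane curves are identified with their strict transforms on~$S$.

Write $B$ as $z^N=\prod_{c=1}^\kappa(t-t_c)^{\alpha_c}$, where $0<\alpha_c<N$ and $N$ divides $\sum\alpha_c$. The member $H_c$ over $t_c$ is called \emph{special}. Put $N_c=N/\gcd(N,\alpha_c)$. The hypothesis on the genus says that
\[
\chi:=\sum_c\Big(1-\frac1{N_c}\Big)-2>0 .
\]
In particular $\kappa\geq3$. So the primitive $N$-th roots of unity are eigenvalues on $H^1(B;\bc)$, and $N\leq5$ by the theorem of Xie, Yu and Zheng.

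We may choose $z$ with the same eigenvalue as $(f/x^d)^{1/N}$, for a linear form~$x$. Then $\prod(t-t_c)^{\alpha_c}$ equals $f/x^d$ times an $N$-th power in $\bc(\bp^2)$. Comparing divisors on $S$ gives the following facts.
\begin{itemize}
\item Every line $L\in\cA$ is a component of a special member $H_c$, and its multiplicity satisfies $\alpha_c\mu_L\equiv1\bmod N$.
\item The other components of $H_c$ have multiplicities divisible by~$N_c$.
\item $N$ divides $m_p$ for all $p\in X$.
\end{itemize}
Also, two members cannot both be $q$-th powers for the same $q>1$, because the general member is irreducible.

Let $\cA_c$ be the set of lines of $\cA$ in $H_c$. Put $d_c=|\cA_c|$ and $m_{c,p}=m_p(\cA_c)$. Let $e_{c,p}$ be the sum of the $\mu_L$ over the lines of $\cA_c$ through~$p$. Then $e_p=\sum_ce_{c,p}$ is the multiplicity at $p$ of $\Lambda=\sum_{L\in\cA}\mu_LL$. For $p\in X$ define the positive integer
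\[
k_p=(\kappa-2)n_p-\sum_c\frac{n_p-e_{c,p}}{N_c}=\chi n_p+\frac{e_p}N .
\]
There are at most $m_p+\sum_c(n_p-e_{c,p})/N_c$ points of $E_p$ over the~$t_c$. By the Riemann--Hurwitz formula there are at least $(\kappa-2)n_p+2$. Hence
\begin{equation}\label{eq-rh}
k_p\leq m_p-2 .
\end{equation}
For divisors $Z,Z'$ supported on fibers of $t$ we will use
\begin{equation}\label{eq-vertical}
\begin{gathered}
n\deg Z=\sum_{p\in X}n_p\mult_pZ,\qquad(\deg Z)^2\leq\sum_{p\in X}(\mult_pZ)^2,\\
\deg Z\deg Z'=Z\cdot Z'+\sum_{p\in X}\mult_pZ\,\mult_pZ' .
\end{gathered}
\end{equation}
The second relation is Zariski's lemma $Z^2\leq0$.

The lines through a base point force the other branches there to have flexes. The next lemma counts them.

\begin{lem}\label{lem-flex}
Let $G$ be a non-linear component of a special member, whose multiplicity $\mu_G$ is minimal among the non-linear components of that member. Put $b_p=\mult_pG$. Then
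\[
\sum_{p\in X}(4-k_p)\,b_p>\frac3{\mu_G}\,G\cdot\Lambda\geq0 .
\]
\end{lem}

\begin{proof}
Let $H$ be the member containing $G$, and let $Q$ be another member. Let $G'$ be the reduced union of the other non-linear components of~$H$. Take general affine coordinates $(x,y)$ centered at $p\in X$. The form
\[
\vartheta=(H\,dQ-Q\,dH)\Big/\prod_CC^{\mu_C-1},
\]
where $C$ runs over the components of all special members, is polynomial and leaves every $C$ invariant. Suppose that $\bar m$ of these components are lines through~$p$. Their product divides $\vartheta(x\partial_x+y\partial_y)$. Let $\bar b$ be the multiplicity at $p$ of the reduced union of the non-linear ones. Then $(\kappa-2)n_p-\bar b\geq k_p$.

In the chart $y=sx$ of $S$ we have $\vartheta=x^r\tilde\vartheta$. Here $r=\bar m+\bar b-(\kappa-2)n_p$, and $\tilde\vartheta$ is given by the same formula as $\vartheta$ in terms of strict transforms. The product of the $\bar m$ lines is $x^{\bar m}\phi(s)$, and the Euler field becomes $x\partial_x$. Hence the coefficient of $dx$ in $\tilde\vartheta$ is divisible by $x^{k_p-1}\phi(s)$.

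Let $g$ and $g'$ be equations of $G$ and $G'$ at a point of $G\cap E_p$. Modulo $g$, the form $\tilde\vartheta$ is a unit times $\phi\,g'\,dg$. Therefore
\begin{equation}\label{eq-div}
x^{k_p-1}\ \text{ divides }\ g'\,\partial_xg\ \text{ on }G .
\end{equation}

Consider a branch of $G$ at the point $s=s_0$ of~$E_p$. Let $u,v,j$ be the orders of $x$, $s-s_0$, $g'$ on it. Let $\epsilon\geq0$ be the order of the pole of $ds/\partial_xg$, which generates the dualizing sheaf of~$G$. By~\eqref{eq-div}, $v-1+\epsilon+j\geq(k_p-1)u$. Linear forms vanish on this branch to the orders $0,u,u+v$. So its inflectional weight is
\[
2u+v-3\geq v-1\geq(k_p-1)u-\epsilon-j .
\]

Let $\gamma=\deg G$, and let $\varepsilon$ be the degree of the conductor of $G\subset S$, so that $\sum\epsilon\leq\varepsilon$. By the Pl\"ucker and adjunction formulas, the total inflectional weight of $G$ is
\[
3\gamma+3(G^2+K_S\cdot G-\varepsilon)=-6\gamma+3G^2+3\sum b_p-3\varepsilon .
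\]
The numbers $u$ at $p$ add up to $b_p$, and all the numbers $j$ add up to at most $G\cdot G'$. Hence
\[
\sum(4-k_p)b_p\geq6\gamma-3G^2-G\cdot G' .
\]
Finally $G\cdot H=0$ on $S$, and the choice of $G$ gives $-G^2\geq G\cdot G'+G\cdot\Lambda/\mu_G$.
\end{proof}

\begin{prop}\label{prop-lines}
All special members are completely reducible.
\end{prop}

\begin{proof}
Otherwise take $G\subset H_c$ as in Lemma~\ref{lem-flex}, of degree~$\gamma$. It contains a point $p\in X$ with $k_p\leq3$. There $n_p\geq\mu_G\geq N_c$ and $e_p\geq m_p\geq N$.

If $N=2$ then $\kappa\geq6$, and if $N=3$ then $\kappa\geq4$. In both cases $\chi n_p\geq2$, so $k_p\geq3$. Then $m_p\geq5$ by~\eqref{eq-rh}, and hence $k_p>3$.

If $N=4$, a member with $N_c=2$ is a square, so there is at most one. The number of members with $N_c=4$ is even, so it is at least four. This gives $\chi n_p\geq3$ and $k_p\geq4$. If $N=5$ and $\kappa\geq4$, then $\chi n_p\geq6$.

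So $N=5$, $\kappa=3$, and $5k_p=2n_p+e_p$ on~$X$. At our point $n_p=e_p=m_p=5$, and thus $\mu_G=5$. Since $e_{c,p}\equiv n_p\bmod5$, the five lines through $p$ belong to one member, where they have multiplicity one. We call such a point \emph{pure}. For that member $\alpha_c=1$. Up to order, $(\alpha_1,\alpha_2,\alpha_3)$ is therefore $(1,2,2)$ or $(1,1,3)$. At most one $\cA_c$ is empty, because $H_c$ is then a fifth power. Congruences below are modulo~$5$, and sums are over~$X$.

\begin{case}
$(\alpha_1,\alpha_2,\alpha_3)=(1,2,2)$.
\end{case}

The multiplicities of the lines are congruent to $1,3,3$, so $n_p\equiv m_{1,p}\equiv3m_{2,p}\equiv3m_{3,p}$. Let $\cB=\cA_2\cup\cA_3$, $x_p=m_{1,p}$ and $y_p=m_p(\cB)$. Then $y_p\neq1$. From $e_p\geq x_p+3y_p$ and~\eqref{eq-rh} we get $n_p\leq2x_p+y_p-5$. As $2n_p\geq3y_p$, it follows that $y_p\leq4x_p-10$. So $x_p\geq3$ on~$X$.

The curve $G$ passes through a pure point of $\cA_1$, so it lies in $H_2$ or~$H_3$. At $p\in X\cap G$ we then have $2n_p\geq3y_p+5$, whence $y_p\leq4x_p-15$. Since $x_p+y_p\equiv0$ and $y_p\neq1$, this forces $x_p\geq5$. As $n_p\geq5$, we get
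\[
5(4-k_p)\leq10-x_p-3y_p\leq x_p-3y_p .
\]
Let $D'=\sum_{L\in\cB}L$. By Lemma~\ref{lem-flex} and~\eqref{eq-vertical},
\[
\gamma d_1-3\gamma|\cB|+3\,G\cdot D'>3\,G\cdot\Lambda\geq3\,G\cdot D',
\]
so $3|\cB|<d_1$.

If $x_p\in\{3,4\}$, then $m_{2,p}m_{3,p}\geq1$ by the congruences. Hence $x_p(x_p-2)\geq\frac35x_p^2-\frac{12}5m_{2,p}m_{3,p}$ on all of~$X$. Summing with~\eqref{eq-vertical},
\[
s(\cA_1)\geq\frac35-\frac{12\,d_2d_3}{5\,d_1^2}\geq\frac35\Big(1-\frac{|\cB|^2}{d_1^2}\Big)>\frac12 .
\]
Also $s(\cB)\geq0$, because $y_p\neq1$. Every mixed point of $\cB\sqcup\cA_1$ lies on at least two lines of~$\cB$. If one of them lay on all lines of $\cB$, it would be the only mixed point, and $\cA$ would be concurrent. So Lemma~\ref{lem-two} applies with $\cC=\cA_1$, and its second inequality fails.

\begin{case}
$(\alpha_1,\alpha_2,\alpha_3)=(1,1,3)$.
\end{case}

The multiplicities are congruent to $1,1,2$, so $n_p\equiv m_{1,p}\equiv m_{2,p}\equiv2m_{3,p}$. If $m_p=5$, then $n_p\leq5$ by~\eqref{eq-rh}, and the congruences leave only $n_p=2$ and the pure points. All other points of $X$ have $m_p\geq10$; let $h$ be their number.

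We first check that equal weights are stable. Fix any point~$q$. A point $p\in X\setminus\{q\}$ lies on at least $m_p-1$ lines that miss $q$, and $m_p^2\leq\frac{25}{12}(m_p-1)(m_p-2)$. So
\[
d^2\leq\sum m_p^2\leq m_q^2+\tfrac{25}{12}(d-m_q)^2 .
\]
As $m_q<d$, this gives $m_q<d/2$. Lemma~\ref{lem-langer} now yields
\begin{equation}\label{eq-hirz}
\sum m_p(m_p-2)\leq\tfrac23d^2 .
\end{equation}

Next we bound $\rho=d/n$. By~\eqref{eq-vertical}, $5\sum k_pb_p=\gamma(2n+\deg\Lambda)-G\cdot\Lambda$ and $5\sum b_p\leq\gamma n$. So Lemma~\ref{lem-flex} gives $\deg\Lambda<2n$, and hence $\rho<2$. On the other hand
\[
10\,m_p(m_p-2)\geq21\,m_pn_p-15\,n_p^2\qquad(p\in X).
\]
This is an equality if $m_p=5$. If $m_p\geq10$, it holds because $8m^2-21mn+15n^2$ is positive definite. Summing and using~\eqref{eq-hirz}, we get $20\rho^2-63\rho+45\geq0$. This polynomial is negative on $[1.1,\,2]$. Therefore $\rho<1.1$.

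Suppose that $\cA_1$ has a pure point, and take $\cB=\cA_1$, $\cC=\cA_2\cup\cA_3$. By the congruences, $m_p(\cC)$ is $0$ or at least $3$ on~$X$. So $s(\cC)\geq\frac13$ by~\eqref{eq-vertical}. A common point of all lines of $\cB$ would be the pure point, which is not mixed. Lemma~\ref{lem-two} gives $s(\cA_1)\leq\frac13$.

In the sum defining $s(\cA_1)$, a pure point of $\cA_1$ contributes $15$. The only negative terms equal $-1$, and they come from points with $m_p\geq10$. So the number $a_1$ of pure points of $\cA_1$ satisfies $15a_1-h\leq d_1^2/3$. This also holds if $a_1=0$, and the same is true for~$\cA_2$. If $a$ is the total number of pure points, then
\begin{equation}\label{eq-pure}
5a-\tfrac23h\leq\tfrac19d^2 .
\end{equation}

Add~\eqref{eq-hirz} and~\eqref{eq-pure}. On the left, a point with $m_p=5$ and $n_p=2$ contributes $15$, a pure point contributes $20$, and any other point contributes $m_p(m_p-2)-\frac23$. Each contribution is at least
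\[
0.79\,\big(2\rho\,m_pn_p-\rho^2n_p^2\big).
\]
For the first kind of point this follows from $\rho<1.1$. For the other two it holds because the bracket is at most~$m_p^2$. The brackets add up to $2\rho dn-\rho^2n^2=d^2$. Hence $0.79\,d^2\leq\frac79d^2$, which is false.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{thm-inv}}]
By Proposition~\ref{prop-lines} and Theorem~\ref{thm-multinet}\eqref{mn1}, some $p\in X$ has $n_p=1$. The $\kappa$ lines through it have multiplicity one, so they belong to $\cA$. Thus all $\alpha_c$ equal $1$, and $N$ divides~$\kappa$. Since $\chi>0$, we cannot have $\kappa=3$. By Theorem~\ref{thm-multinet}\eqref{mn2} the pencil is the Hesse pencil, and $\kappa=N=4$. Its four triangles are reduced, so $\cA$ consists of their twelve lines.
\end{proof}

\section{Holomorphic forms and further applications}\label{sec-forms}

A holomorphic $1$-form $\omega$ on $Y$ that is an eigenvector of $T$ can be viewed as a multivalued form on~$U$. It has \emph{exponent} $a\in(0,1)$ if it is multiplied by $e^{2\pi ia}$ along each meridian. Near a general point of a line $\ell=0$, the surface $Y$ has $\ell^{1/d}$ as a coordinate, and $\omega$ has a primitive that is an eigenfunction. Hence
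\begin{equation}\label{eq-local}
\omega=d(\ell^a\,u),\qquad u\text{ holomorphic}.
\end{equation}

The next lemma is the argument of~\cite{py}, applied to~$\omega$.

\begin{lem}\label{lem-exp}
A non-zero eigenform has exponent $a<\frac23$.
\end{lem}

\begin{proof}
By~\eqref{eq-local}, $f^{1-a}\omega$ is a polynomial form. It defines a foliation of degree $e\leq(1-a)d-2$ that leaves all lines of $\cA$ invariant. This foliation is not a pencil of lines. So its inflection polynomial, which has degree $3e$ and vanishes on the invariant lines, is non-zero. Thus $d\leq3e$.
\end{proof}

\begin{lem}\label{lem-wedge}
Let $\omega,\omega'$ have exponents $a,a'$. If $a+a'\geq1$, or if $a=a'=\frac25$, then $\omega\wedge\omega'=0$.
\end{lem}

\begin{proof}
By~\eqref{eq-local}, $\omega\wedge\omega'=f^{a+a'-1}Q\,\Omega$. Here $\Omega$ generates $\Omega^2_{\bp^2}(3)$, and $Q$ is a polynomial of degree $(1-a-a')d-3$. This settles the first case. In the second case $\deg Q=d/5-3$. Suppose that $Q\neq0$.

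At an intersection point $p$, let $f_p$ be the product of the lines through $p$, and let $\mathcal E$ be the Euler field centered at~$p$. By~\eqref{eq-local} and Hartogs' theorem, $\omega(\mathcal E)=f_p^a\sum_{j\geq0}u_j$ with $u_j$ homogeneous of degree~$j$. Therefore
\[
\omega=\omega_p+d\Big(f_p^a\sum_j\frac{u_j}{am_p+j}\Big),
\]
where $\omega_p$ is closed and vanishes on $\mathcal E$. So $\omega_p$ is pulled back from~$E_p$. If $\omega_p\neq0$, then $am_p$ is an integer, so $m_p=5r$. Decompose $\omega'$ in the same way. As $\omega_p\wedge\omega'_p=0$, all terms of $\omega\wedge\omega'$ have homogeneous degree at least~$2r$. This means that $\mult_pQ\geq3r-2\geq m_p/5$.

Let $\nu>0$ and $\nu_p\geq0$ be the integrals of $i\,\omega\wedge\bar\omega$ over the pull-backs to $Y$ of a general line and of~$E_p$. If $\omega_p=0$, then $\nu_p=0$. Every plane curve $C$ satisfies $\nu\deg C\geq\sum\nu_p\mult_pC$. Equality holds for $C=\{f=0\}$, because $\omega$ vanishes on rational curves. Hence
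\[
\nu\,(d/5-3)\geq\sum\nu_pm_p/5=\nu\,d/5,
\]
a contradiction.
\end{proof}

By the theorem of Xie, Yu and Zheng, $H^1(Y;\bq)=V_2\oplus V_3\oplus V_4\oplus V_5$, where $V_r$ is the Hodge substructure on which the eigenvalues of $T$ have order~$r$.

\begin{prop}\label{prop-hodge}
\begin{enumerate}
\item $\dim V_2\leq2$.
\item $T$ acts by scalars on $V_3^{1,0}$ and on $V_4^{1,0}$.
\item $V_5$ is zero, or it is the first cohomology of a simple abelian surface isogenous to the Jacobian of $y^2=x^5+1$.
\end{enumerate}
\end{prop}

\begin{proof}
Lemma~\ref{lem-exp} excludes the exponents $\frac23$ and $\frac34$, which proves~(2).

The forms of exponent $\frac12$ span $V_2^{1,0}$. Those of exponents $\frac25$ and $\frac35$ together span a space of dimension $\frac14\dim V_5$. Suppose that one of these two spaces contains two independent eigenforms. By Lemma~\ref{lem-wedge} and the Castelnuovo--de Franchis theorem, they are pulled back by a fibration over a curve of genus at least two. The fibers are the leaves of an eigenform, so the fibration is invariant. But the curve of Theorem~\ref{thm-inv} has only one holomorphic form with eigenvalue $-1$, and none with an eigenvalue of order five.

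So $\dim V_2\leq2$ and $\dim V_5\leq4$. If $V_5\neq0$, it has complex multiplication by $\bq(e^{2\pi i/5})$. The CM types of this field are primitive and conjugate to one another, which gives~(3).
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{thm-main}}]
For the Hesse arrangement see Example~\ref{ex-hesse}. Conversely, a morphism as in the statement extends to $Y$, and its Stein factorization is a fibration over a curve $B$ of genus at least two. By Proposition~\ref{prop-hodge}(1), the image of $H^1(B;\bq)$ contains an irreducible Hodge substructure $V$ of $V_3\oplus V_4\oplus V_5$.

By Proposition~\ref{prop-hodge}(2), $V_3$ and $V_4$ come from powers of elliptic curves with complex multiplication by $\bq(\sqrt{-3})$ and $\bq(\sqrt{-1})$. So the three summands have no irreducible factor in common, and $V$ lies in one of them. Then $V$ is stable under $T$, by~(2) or~(3). Hence $V^{1,0}$ contains an eigenform, and the fibration is invariant. Theorem~\ref{thm-inv} applies.
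\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{thm-five}}]
Assume first that $\lambda$ is an eigenvalue. By Proposition~\ref{prop-hodge}(3) it is simple, and $V_5$ defines a morphism from $Y$ to an abelian surface $J$ isogenous to the stated Jacobian. If its image were a curve, $V_5$ would be pulled back by a fibration over a curve of genus at least two. We have just seen that such a fibration is invariant, and Theorem~\ref{thm-inv} excludes it. So $Y\to J$ is surjective.

Now suppose that $\xi_\lambda$ is pulled back from $\Sigma_1(C_\varphi)$. The image of $\pi_1(U)$ has finite index in the orbifold group, so pulling back gives a non-zero class in $H^1(U;\bc_{\xi_\lambda})\subset V_5\otimes\bc$. In particular $\lambda$ is an eigenvalue. This class vanishes on the curves of $Y$ that lie over the general fibers of $U\to C_\varphi$. As $V_5$ is irreducible, all of $V_5$ vanishes on them. They are therefore contracted in $J$, which contradicts surjectivity. Finally, if $\lambda$ is an eigenvalue, then $\xi_\lambda$ is isolated by~\cite[Theorem~1]{acm}.
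\end{proof}

\begin{cor}
Assume that $\cA$ is not the Hesse arrangement. Then every positive-dimensional component of $\Sigma_k(F)$ is pulled back from an orbifold of genus $0$ or~$1$, and $\pi_1(Y)$ has no non-abelian free quotient.
\end{cor}

\begin{proof}
Combine Theorem~\ref{thm-main} with~\cite[Theorem~1]{acm} and with the Siu--Beauville theorem~\cite[Chapter~2]{abckt}. The latter says that a compact K\"ahler manifold whose fundamental group has a non-abelian free quotient fibers over a curve of genus at least two.
\end{proof}

\section{Examples}\label{sec-exam}

\begin{example}\label{ex-hesse}
Put $u=xyz$ and $v=x^3+y^3+z^3$. The Hesse arrangement has the equation $f=u(v^3-27u^3)$. So $(u,v)$ maps $F$ onto the smooth affine quartic $u(v^3-27u^3)=1$, which has genus three.
\end{example}

\begin{example}
For $r\geq2$ consider the multinet
\[
x^r(y^r-z^r)+y^r(z^r-x^r)+z^r(x^r-y^r)=0,
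\]
with the standard metric. The three coordinate points have $n_p=r$, and Theorem~\ref{thm-binary} is an equality at each of them. The other $r^2$ base points are transversal. At these points the sum in Theorem~\ref{thm-binary} equals $\frac34$, so the theorem fails in degree one.
\end{example}

\begin{example}
Let $u$, $v$ and $u+v$ be the three classes of a $3$-net. The Milnor fiber maps onto the curve $uv(u+v)=1$, of genus one, so the bound on the genus in Theorem~\ref{thm-main} is optimal. The non-reduced equation $uv(u+v)^3$ leads to a curve of genus two and to eigenvalues of order five. So both main theorems need $f$ to be reduced. They also fail for five concurrent lines, whose Milnor fiber is the product of $\bc$ with a curve of genus six.
\end{example}

\end{document}
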